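\documentclass[11pt, letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{bigthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Weighted Matching in the Simultaneous Robust Communication Model:\\ Two-Thirds Is Optimal}
\author{Claude}
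\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well maximum weight matching can be approximated when the edges of an $n$-vertex graph are split at random among $k$ machines, and each machine sends one message of near-linear size to a coordinator. This is the setting of randomized composable coresets. The best known ratios were $2/3-\epsilon$ for unweighted graphs [Assadi, Bateni, Bernstein, Mirrokni and Stein, SODA 2019] and $1/2-\epsilon$ for weighted graphs [Assadi, Bateni and Mirrokni, ICML 2019], and no lower bound excluded $1-\epsilon$. We show that the answer is $2/3$ in both cases.

First, we give a coreset with $O(n/\epsilon^{3.5})$ edges that achieves a $(2/3-\epsilon)$-approximation in expectation, for general graphs, arbitrary weights and every $k$. It builds on the approach of Hashemi and Wrzos-Kaminska [APPROX 2024], who treat a weighted edge as a batch of correlated unweighted edges.

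Second, we prove that a $(2/3+\epsilon)$-approximation needs messages of $n^{1+\Omega(1/\log\log n)}$ bits whenever $\log n\le k\le n^{1-\Omega(1)}$, even for unweighted bipartite graphs. Messages of size $O(n\polylog n)$ already fail for $k=(\log\log n)^{1+\Omega(1)}$. This separates the model from random-order streams, where a $(1-\epsilon)$-approximation is now known.
\end{abstract}

\section{Introduction}

A simple way to find a large matching in a graph that does not fit on one machine is the following. Assign every edge to one of $k$ machines at random, let each machine select a few of its edges, and solve the problem on the union of the selected edges. A selection rule of this kind is called a \emph{randomized composable coreset} \cite{MZ15,AK17}. If the machines may send arbitrary messages instead of subgraphs, we obtain the \emph{simultaneous robust communication model}. The interesting message size is $O(n\polylog n)$, where $n$ is the number of vertices. The randomness of the partition is essential, since under adversarial partitions such messages do not give any constant approximation \cite{Kon15,AKLY16}.

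For unweighted graphs, Assadi and Khanna \cite{AK17} showed that a maximum matching is a coreset with a constant ratio. Assadi, Bateni, Bernstein, Mirrokni and Stein \cite{ABBMS19} reached the ratio $2/3-\epsilon$ with $O(n \polylog n)$ edges. Kapralov, Maystre and Tardos \cite{KMT21} obtained $1/2-o(1)$ in bipartite graphs with only $n-1$ edges, and showed that their particular coreset does not beat $2/3$. The known general lower bounds \cite{AK17} are at most linear in $n$ per machine, so they do not limit the ratio of near-linear coresets.

Less is known for weighted graphs. To the best of our knowledge, the best ratio is $1/2-\epsilon$, due to Assadi, Bateni and Mirrokni \cite{ABM19}, in a variant of the model where each edge is given to several machines. Two questions have therefore remained open: whether weighted graphs admit the ratio $2/3$, and whether $2/3$ can be beaten at all. The second question has gained interest recently. In random-order streams, $2/3$ was also the best ratio for a time \cite{Ber20}, but it was first beaten \cite{AB21a} and then improved to $1-\epsilon$ \cite{FHM26}.

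We answer both questions. Our first result extends the ratio $2/3$ to weighted graphs. The size of the coreset does not depend on the weights, and each edge is given to a single machine.

\begin{bigthm}\label{thm:coreset}
For every $\epsilon\in(0,1)$, there is a polynomial-time randomized composable coreset with $O(n/\epsilon^{3.5})$ edges that achieves a $(\frac23-\epsilon)$-approximation of the maximum weight matching in expectation. This holds for general graphs, arbitrary positive weights and any number of machines.
\end{bigthm}

Taking $k\approx\sqrt{m/n}$ for a graph with $m$ edges gives the same ratio in two rounds of massively parallel computation, with $O_\epsilon(\sqrt{mn})$ words per machine. Our second result shows that the ratio is optimal. It applies to arbitrary protocols, and not only to coresets.

\begin{bigthm}\label{thm:lower}
Fix constants $\epsilon,\gamma\in(0,\frac13)$, and let $\log n\le k\le n^{1-\gamma}$. Suppose that a $k$-machine simultaneous robust protocol finds a $(\frac23+\epsilon)$-approximate maximum matching with probability more than $\epsilon$ on every unweighted bipartite $n$-vertex graph. Then it uses messages of $n^{1+\Omega(1/\log\log n)}$ bits.
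\end{bigthm}

Some upper limit on $k$ is needed, because for $k\ge n/\polylog n$ each machine can afford to send its whole input. At the other end of the range, the lower bound starts to apply with very few machines.

\begin{bigthm}\label{thm:few}
Fix a constant $\epsilon\in(0,\frac13)$, and let $k\le\log n$ be larger than a suitable constant depending on $\epsilon$. Then every protocol as in Theorem~\ref{thm:lower} uses messages of $n\cdot2^{\Omega(k/\log k)}$ bits.
\end{bigthm}

Together, the three theorems show that the optimal ratio for messages of size $O(n\polylog n)$ is exactly $2/3$, with or without weights, whenever
\[
(\log\log n)^{1+\gamma}\le k\le n^{1-\gamma}.
\]
We do not determine the optimal ratio for smaller $k$, such as constant $k$.

\subsection{Related Work}
In the \emph{one-way} robust model, the parties speak in turn, and each sees the previous message. Following \cite{AB21b}, Azarmehr and Behnezhad \cite{AzB23} obtained the ratio $5/6$ for two parties, and about $\frac23+\frac1{3k}$ for $k$ parties. Hashemi and Wrzos-Kaminska \cite{HW24} extended these results and Bernstein's random-order streaming algorithm \cite{Ber20} to weighted graphs. The $(1-\epsilon)$-approximation of Farhadi, Hajiaghayi and Mahdavi \cite{FHM26} for random-order streams can also be run by parties who speak in turn. Theorem~\ref{thm:lower} thus separates one-way from simultaneous protocols. For adversarial inputs, the optimal ratio is $2/3$ in two-party one-way communication \cite{GKK12,AB19,BDL21} and $1/2$ in single-pass streams \cite{AJX26}. Reductions from weighted to unweighted problems by unfolding appear in \cite{KLST01,BDL21,HW24}, and in \cite{DG26} for matroid intersection.

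\section{Technical Overview}\label{sec:tech}

The coreset of \cite{ABBMS19} is an edge-degree constrained subgraph (EDCS) \cite{BS15}. Up to a small slack, this is a subgraph $H$ in which $\deg_H(u)+\deg_H(v)$ is at most $\beta$ for the edges of $H$, and at least $\beta$ for the other edges. We first explain how to handle weights, and then why the ratio cannot be improved.

\subsection{Unfolding and Batches}
Graph unfolding \cite{KLST01,BDL21} replaces an edge $uv$ of integer weight $w$ by the $w$ unweighted edges $u^iv^{w-i+1}$, where $u^1,u^2,\dots$ are copies of $u$. In a randomized model this creates a difficulty: all copies of an edge go to the same place, so the unfolded graph is not randomly partitioned. The key idea of Hashemi and Wrzos-Kaminska \cite{HW24} is to regard these copies as a \emph{batch}, to show that the EDCS analysis tolerates batches, and to refold inside a suitable bipartite subgraph. We follow this plan.

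Two things have to change. First, their algorithm builds one subgraph $H$ on a prefix of the input and tests all later edges against it. Simultaneous machines cannot share such a subgraph. Second, they bound the batch size with the weight reduction of \cite{GP13}, which costs a factor $(1/\epsilon)^{\Theta(1/\epsilon)}\log R$ for weight ratio $R$.

We give each vertex a continuum of copies, and cut every unfolded edge into $q=O(1/\epsilon)$ \emph{blocks} of equal length. A batch then has $q$ members, whatever the weight of the edge. Each machine computes a fractional EDCS on its blocks by maximizing a concave quadratic function, and samples edges according to the result.

\subsection{Agreement Between the Machines}
As in \cite{ABBMS19}, we compare every machine with one EDCS of the whole graph, whose parameter is $k$ times larger. In our setting this comparison takes the form of an inequality in $L^2$, and it reduces the problem to a variance calculation. Batches do no harm there, because the blocks of one edge use disjoint vertex copies. Consequently, the machines have nearly the same degrees, and an edge that is rejected by its own machine has large edge-degree at the first machine as well.

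It remains to compare these degrees with a vertex cover. Consider an unweighted bipartite EDCS, with degrees $d$ scaled so that $\beta=1$, and let $K$ be a vertex cover of the stored edges. Summing the degree constraints gives $\sum_v d_v^2\le\sum_{v\in K}d_v$, and hence $\sum_{v\notin K}d_v^2\le|K|/4$. A rejected edge $uv$ has $d_u^2+d_v^2\ge1/2$. So a matching has at most $|K|/2$ edges that avoid $K$, which gives the ratio $2/3$. We carry out this calculation on blocks. For non-bipartite graphs we use a random bipartition that preserves an optimal matching, as in \cite{AB19,BDL21,HW24}.

\subsection{The Lower Bound}
We start from the hard instance of Goel, Kapralov and Khanna \cite{GKK12} for adversarial partitions. It consists of a dense union of large induced matchings, one of which is special, and of \emph{outer} edges that match all vertices outside the special matching. A protocol can beat $2/3$ only by recovering part of the special matching. Under a random partition, this instance fails for two reasons.

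\paragraph{A machine sees some outer edges.} These reveal which matching is special. We therefore attach outer vertices everywhere, but with two different degree distributions. Under one of them almost all outer vertices have degree $0$, and under the other almost all have degree $1$. The remaining vertices have large degrees, chosen so that the first $L$ moments of the two distributions agree. They are too few to change the matching size by much. Yet for $k\gg L$, the two distributions are within distance $2^{-L}$ after sampling. Moment matching of this kind is known from support size estimation \cite{RRSS09,WY19}.

\paragraph{A machine sees too few edges.} When $k$ is large, a machine can send all of its input. Replacing each edge by a dense bipartite graph does not help, since a small sample of that graph contains a large matching. Instead, we make a small fraction of the vertices into \emph{hubs} of degree $k$, an idea used by Assadi and Khanna \cite{AK17}. Edges at hubs have a small vertex cover, but in the view of one machine they are hard to tell from the useful edges. We show that only an $O(1/k)$ fraction of the information in a message concerns useful edges. This cancels the factor $k$ that comes from summing over the machines.

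\medskip
Section~\ref{sec:coreset} proves Theorem~\ref{thm:coreset}, and Section~\ref{sec:lower} proves Theorems~\ref{thm:lower} and~\ref{thm:few}.

\section{Notation and Preliminaries}

Graphs are simple, have vertex set $V=[n]$ and have positive edge weights $w_e$. We identify a graph with its edge set. We write $\mu_w(G)$ for the maximum weight of a matching in $G$, and $\mu(G)$ for the maximum size of a matching. Logarithms are to base $2$.

\subsection{Models}
\begin{description}
\item[Simultaneous robust communication] Each edge of $G$ goes to a uniformly random machine in $[k]$, independently of the other edges. Machine $j$ receives the graph $G_j$ and sends a message $\Pi_j$ of $s$ bits to a coordinator, who outputs a set $M$ of disjoint vertex pairs. All parties may share random bits. We allow $M$ to contain non-edges, and count only $M\cap G$. This convention only strengthens the lower bounds.
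\item[Randomized composable coresets] Every machine applies the same rule, with private randomness, to select a subgraph $C(G_j)\subseteq G_j$. The coreset achieves an $\alpha$-approximation in expectation if $\E[\mu_w(\bigcup_jC(G_j))]\ge\alpha\,\mu_w(G)$ for every $G$.
\end{description}
A protocol whose expected ratio exceeds $\frac23+2\epsilon$ achieves the ratio $\frac23+\epsilon$ with probability more than $\epsilon$. Our lower bounds therefore also cover guarantees in expectation.

\subsection{Matchings}
\begin{thm}[Egerv\'ary, see \cite{Sch03}]\label{thm:egervary}
For every weighted bipartite graph $F$, there is $y\in\mathbb{R}_{\ge0}^V$ such that $y_u+y_v\ge w_{uv}$ for all $uv\in F$ and $\sum_uy_u=\mu_w(F)$.
\end{thm}

\begin{defn}[Ruzsa--Szemer\'edi graph]
An $(N,r,t)$-RS graph is a bipartite graph with $N$ vertices on each side whose edge set is partitioned into $t$ induced matchings of size $r$.
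\end{defn}

\begin{thm}[\cite{GKK12}, building on \cite{FLNRRS02}]\label{thm:rs}
For every constant $\eta\in(0,\frac12)$ and all sufficiently large $N$, there is an $(N,r,t)$-RS graph with $r=\lceil(\frac12-\eta)N\rceil$ and $t=N^{\Omega_\eta(1/\log\log N)}$.
\end{thm}

\subsection{Probability and Information}
If $X$ is a sum of independent indicators and $\E X\le T$, then $\Pr[X>2T]\le e^{-T/3}$ by the Chernoff bound. We write $d_{\mathrm{TV}}$ for total variation distance and $I(\cdot\,;\cdot)$ for mutual information. Besides the chain rule, we need the following form of Fano's inequality (see \cite{CT06}).

\begin{thm}\label{thm:fano}
Let $X$ be uniform on a set of size $g\ge2$, and let $\hat X$ be a function of a random variable $\Pi$. Then $\Pr[\hat X=X]\le(I(X;\Pi)+1)/\log g$.
\end{thm}

\section{$2/3$-Approximate Coresets for Weighted Graphs}\label{sec:coreset}

This section proves Theorem~\ref{thm:coreset}. Section~\ref{sec:blocks} defines the fractional EDCS, and Section~\ref{sec:algo} gives the coreset and bounds its size. Section~\ref{sec:batch} shows that the machines have similar degrees. Section~\ref{sec:nonbip} refolds and completes the proof.

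\begin{defn}[Parameters]
Assume without loss of generality that $1/\epsilon$ is an integer. Set
\[
q=\frac8\epsilon,\qquad \theta=\frac\epsilon{36},\qquad \delta=\Bigl(\frac\epsilon{108}\Bigr)^2,\qquad T=\frac{nq}{\delta\sqrt\theta}=O(n/\epsilon^{3.5}).
\]
\end{defn}

\subsection{Unfolding into Blocks}\label{sec:blocks}
Let $\Omega=V\times(0,\infty)$, with the Lebesgue measure on each line $\{u\}\times(0,\infty)$. We write $|S|$ for the measure of $S\subseteq\Omega$. Norms and inner products are those of $L^2(\Omega)$. We write $\|f\|_u$ for the norm of the restriction of $f$ to the line of $u$, and put $\|f\|_e^2=\|f\|_u^2+\|f\|_v^2$ for an edge $e=uv$.

\begin{defn}[Blocks]
An edge $e=uv$ with $u<v$ has $q$ blocks $b=(e,i)$, $i\in[q]$. The block $b$ has \emph{length} $\ell_b=w_e/q$ and \emph{support}
\[
\{u\}\times\bigl((i-1)\ell_b,\,i\ell_b\bigr]\ \cup\ \{v\}\times\bigl(w_e-i\ell_b,\,w_e-(i-1)\ell_b\bigr].
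\]
Let $a_b$ be the indicator function of the support, and let $\cB(F)$ be the set of blocks of a graph $F$. For $x\in\mathbb{R}_{\ge0}^{\cB(F)}$, define
\[
d_x=\sum_bx_ba_b,\qquad \val(x)=\sum_bx_b\ell_b .
\]
We write $d_{x,e}$ for the part of $d_x$ that comes from the blocks of $e$.
\end{defn}

The blocks of one edge have disjoint supports. Hence
\begin{equation}\label{eq:batch}
\|d_{x,e}\|^2=2\sum_{b\in\cB(e)}x_b^2\,\ell_b .
\end{equation}

\begin{defn}[Fractional EDCS]
Let $\delta'>0$ and $D\in L^2(\Omega)$. A vector $x\in[0,\delta']^{\cB(F)}$ is \emph{balanced against $D$} if every $b\in\cB(F)$ satisfies:
\begin{itemize}
\item (P1) if $x_b>0$, then $\ip{a_b}{D}\le\ell_b$;
\item (P2) if $x_b<\delta'$, then $\ip{a_b}{D}\ge\ell_b$.
\end{itemize}
We call $x$ a \emph{$\delta'$-EDCS of $F$} if it is balanced against $d_x$.
\end{defn}

\begin{lemma}\label{lem:basic}
Every graph $F$ has a $\delta'$-EDCS, and for rational data one can be found in polynomial time. Every $\delta'$-EDCS $x$ of $F$ satisfies
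\[
\|d_x\|^2\le\val(x)\le2\mu_w(F).
\]
\end{lemma}
\begin{proof}
Maximize the concave function $\val(x)-\frac12\|d_x\|^2$ over $[0,\delta']^{\cB(F)}$. Its partial derivative in $x_b$ is $\ell_b-\ip{a_b}{d_x}$, so a maximizer satisfies P1 and P2. The coefficients $\ip{a_b}{a_{b'}}$ are computed by intersecting intervals, and convex quadratic programs can be solved exactly in polynomial time \cite{KTK80}.

By P1, $\|d_x\|^2=\sum_bx_b\ip{a_b}{d_x}\le\val(x)$. For the second inequality, take the greedy matching of $F$ in order of decreasing weight. Let $y_u$ be the weight of its edge at $u$, or $0$ if there is none. Then $\sum_uy_u\le2\mu_w(F)$, and every edge $e$ has an endpoint $u$ with $y_u\ge w_e$. Charge the blocks of $e$ to such an endpoint.

Let $f_u$ be the restriction of $\sum_{b\text{ charged to }u}x_ba_b$ to the line of $u$, and let $m_u=\int f_u=\sum_{b\text{ charged to }u}x_b\ell_b$. Since $0\le f_u\le d_x$, property P1 gives
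\[
\|f_u\|^2\le\ip{f_u}{d_x}\le\sum_{b\text{ charged to }u}x_b\ip{a_b}{d_x}\le m_u .
\]
The function $f_u$ vanishes outside $\{u\}\times(0,y_u]$. By Cauchy--Schwarz, $m_u^2\le y_u\|f_u\|^2\le y_um_u$. So $m_u\le y_u$, and $\val(x)=\sum_um_u\le2\mu_w(F)$.
\end{proof}

The next lemma plays the role of the degree distribution lemma of \cite{ABBMS19}.

\begin{lemma}[Comparison]\label{lem:compare}
Let $x$ be a $\delta$-EDCS of $F$, and let $z\in[0,\delta]^{\cB(F)}$ be balanced against $D$. Then $\|d_x-D\|\le\|d_z-D\|$.
\end{lemma}
\begin{proof}
If $x_b>z_b$, then $x_b>0$ and $z_b<\delta$, so $\ip{a_b}{d_x}\le\ell_b\le\ip{a_b}{D}$. If $x_b<z_b$, both inequalities are reversed. Thus $(x_b-z_b)\ip{a_b}{D-d_x}\ge0$ for every $b$. Summing gives $\ip{d_x-d_z}{D-d_x}\ge0$, that is,
\[
\|D-d_x\|^2\le\ip{D-d_z}{D-d_x}.
\]
The lemma follows by Cauchy--Schwarz.
\end{proof}

Taking $D=d_z$ shows that all $\delta$-EDCS of $F$ have the same degree function. We denote it by $d(F)$.

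\subsection{The Coreset}\label{sec:algo}
Each machine runs Algorithm~\ref{alg:coreset} on its input. It does not need to know $k$.

\begin{algorithm}[H]
\caption{The coreset of a weighted graph $F$}\label{alg:coreset}
\DontPrintSemicolon
Compute a $\delta$-EDCS $x$ of $F$, and let $d=d_x$.\;
\emph{Mark} each edge $e$ independently with probability $\pi_e=\max_{b\in\cB(e)}x_b/\delta$.\;
Call $e=uv$ \emph{light} if $w_e<\theta\cdot\max\{\|d\|_u^2,\|d\|_v^2\}$.\;
\emph{Select} the marked edges that are not light.\;
If at most $2T$ edges are selected, send them. Otherwise send nothing.\;
\end{algorithm}

\begin{lemma}\label{lem:size}
For every $F$, the expected number of selected edges is at most $T$.
\end{lemma}
\begin{proof}
Fix a vertex $u$, and let $F_u$ be the set of edges at $u$ that are not light. If $\|d\|_u=0$, then no edge at $u$ is marked. Otherwise put $\omega=\theta\|d\|_u^2$. Define $\psi(u,s)=1/\max\{s,\omega\}$ on the line of $u$, and $\psi=0$ elsewhere. Then $\|\psi\|^2=2/\omega$.

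An edge $e\in F_u$ has $w_e\ge\omega$, so $\psi\ge1/w_e$ on $\{u\}\times(0,w_e]$. Each of its blocks therefore has $\ip{a_b}{\psi}\ge1/q$. It follows that
\[
\sum_{e\in F_u}\pi_e\le\frac1\delta\sum_{b\in\cB(F_u)}x_b\le\frac q\delta\ip{d}{\psi}\le\frac q\delta\,\|d\|_u\sqrt{2/\omega}=\frac q\delta\sqrt{2/\theta}.
\]
Summing over $u$ counts every edge twice, which gives the lemma.
\end{proof}

For the rest of this section, fix the input graph $G$ and a maximum weight matching $M^*$, and write $\mu=\mu_w(G)$. Let $d_j=d(G_j)$, and let $j(e)$ be the machine that receives $e$. Let $U$ be the set of edges \emph{selected} by some machine. We account for the last line of Algorithm~\ref{alg:coreset} at the end.

\subsection{Degrees Under Batched Sampling}\label{sec:batch}
Let $x^*$ be a $(\delta/k)$-EDCS of the whole graph $G$, and let $d^*=d_{x^*}$. These objects are not random, and they are used only in the analysis.

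\begin{lemma}\label{lem:conc}
We have $\E\|d_1-d^*\|^2\le4\delta\mu$.
\end{lemma}
\begin{proof}
Set $z_b=kx^*_b$ for $b\in\cB(G_1)$. Then $z\in[0,\delta]^{\cB(G_1)}$ is balanced against $d^*$, so $\|d_1-d^*\|\le\|d_z-d^*\|$ by Lemma~\ref{lem:compare}. The function
\[
d_z=\sum_{e\in G}k\,\one[e\in G_1]\,d_{x^*,e}
\]
is a sum of independent terms, one for each batch, and its mean is $d^*$. By Equation~\eqref{eq:batch} and Lemma~\ref{lem:basic},
\[
\E\|d_z-d^*\|^2=(k-1)\sum_e\|d_{x^*,e}\|^2\le2k\sum_b(x^*_b)^2\ell_b\le2\delta\val(x^*)\le4\delta\mu.\qedhere
\]
\end{proof}

A machine holds only a $1/k$ fraction of $M^*$, and its error could in principle be concentrated on the endpoints of exactly these edges. We exclude this by a leave-one-out argument, as is common for randomized coresets \cite{MZ15,BENW15}.

\begin{lemma}\label{lem:agree}
Let $\Delta^2=\sum_{e\in M^*}\|d_{j(e)}-d_1\|_e^2$. Then $\E\Delta^2\le36\delta\mu$.
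\end{lemma}
\begin{proof}
We first show that for every $F\subseteq G$ and $e\in G$,
\begin{equation}\label{eq:stable}
\|d(F\cup\{e\})-d(F)\|^2\le2\delta^2w_e .
\end{equation}
We may assume that $e\notin F$. Let $x$ be a $\delta$-EDCS of $F\cup\{e\}$. Its restriction to $\cB(F)$ is balanced against $d_x$. Lemma~\ref{lem:compare} then gives $\|d(F)-d_x\|\le\|d_{x,e}\|$, and \eqref{eq:stable} follows from \eqref{eq:batch}.

For a fixed edge $e$, the graph $G_{j(e)}$ has the same distribution as $G_1\cup\{e\}$. Therefore
\[
\E\|d_{j(e)}-d^*\|_e^2=\E\|d(G_1\cup\{e\})-d^*\|_e^2\le2\,\E\|d_1-d^*\|_e^2+4\delta^2w_e .
\]
The edges of $M^*$ are disjoint, so by Lemma~\ref{lem:conc} the right-hand sides sum to at most $12\delta\mu$ over $e\in M^*$. Finally,
\[
\E\Delta^2\le2\sum_{e\in M^*}\E\|d_{j(e)}-d^*\|_e^2+2\,\E\|d_1-d^*\|^2\le32\delta\mu.\qedhere
\]
\end{proof}

\subsection{Refolding in General Graphs}\label{sec:nonbip}
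Choose uniformly random signs $\tau_u\in\{-1,1\}$, subject to the two endpoints of each edge of $M^*$ having opposite signs. The signs are independent of the partition and the marks. Let $\widetilde G$ be the bipartite graph formed by the edges of $G$ whose endpoints have opposite signs. It contains $M^*$.

Apply Theorem~\ref{thm:egervary} to $U\cap\widetilde G$ to obtain $y$, and define
\[
\bar y_u=y_u+\theta\|d_1\|_u^2,\qquad K=\{(u,s)\in\Omega:s\le\bar y_u\}.
\]
By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:K}
|K|=\sum_u\bar y_u\le\mu_w(U)+2\theta\mu\le2\mu .
\end{equation}
Say that an edge $uv$ is \emph{covered} if $\bar y_u+\bar y_v\ge w_{uv}$. Every edge of $U\cap\widetilde G$ is covered. So is every edge of $\widetilde G$ marked by machine $1$, because such an edge is either selected or light.

\begin{lemma}\label{lem:outside}
Let $\xi=\|d_1\one_{\Omega\setminus K}\|$. Then $\E\xi^2\le\frac14\E|K|+4\sqrt\delta\,\mu$.
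\end{lemma}
\begin{proof}
Let $x$ and $\pi$ be the values computed by machine $1$. We construct an unbiased estimate $x'$ of $x$ that uses only covered edges. For $e=uv\in G_1$, put $c_e=1$ if $e\in M^*$, and $c_e=1-\tau_u\tau_v$ otherwise. If $\pi_e>0$, let
\[
m_e=\frac{c_e\,\one[e\text{ is marked}]}{\pi_e},\qquad x'_b=m_ex_b\quad\text{for }b\in\cB(e).
\]
On all other blocks, set $x'_b=x_b=0$.

Condition on the partition. We have $\E c_e=1$ and $\E c_e^2\le2$, so $\E m_e=1$ and $\E m_e^2\le2/\pi_e$. Consider distinct edges $e=uv$ and $e'=uv'$ that share an endpoint. If one of them lies in $M^*$, then $\E[c_ec_{e'}]=1$. Otherwise $\E[c_ec_{e'}]=1+\E[\tau_v\tau_{v'}]\le1$. In both cases $\Cov(m_e,m_{e'})\le0$. The functions $d_{x,e}$ are non-negative, and they are orthogonal for disjoint edges. Using \eqref{eq:batch} and $x_b\le\delta\pi_e$, we get
\begin{equation}\label{eq:var}
\E\|d_{x'}-d_1\|^2\le\sum_{e:\pi_e>0}\frac2{\pi_e}\|d_{x,e}\|^2\le4\delta\val(x)\le8\delta\mu .
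\end{equation}
Moreover, $\E\val(x')=\val(x)$.

If $x'_b>0$, then the edge $e=uv$ of $b$ is marked and lies in $\widetilde G$, so it is covered. For every $s\in(0,w_e)$, at least one of $(u,s)$ and $(v,w_e-s)$ then belongs to $K$. Hence $\ip{a_b}{\one_K}\ge\ell_b$, and summing gives $\ip{d_{x'}}{\one_K}\ge\val(x')$. Therefore
\begin{align*}
\xi^2&\le\val(x)-\int_Kd_1^2&&\text{by Lemma~\ref{lem:basic}}\\
&\le\val(x)-\val(x')+\ip{d_{x'}-d_1}{\one_K}+\int_K(d_1-d_1^2)\\
&\le\val(x)-\val(x')+\|d_{x'}-d_1\|\sqrt{2\mu}+\frac{|K|}4&&\text{by \eqref{eq:K}.}
\end{align*}
Take expectations and apply \eqref{eq:var}.
\end{proof}

\begin{lemma}\label{lem:ratio}
We have $\E\mu_w(U)\ge\frac23(1-\epsilon)\mu$.
\end{lemma}
\begin{proof}
Split $M^*$ into three parts, according to the decision of machine $j(e)$ on the edge $e$.

\emph{Selected edges.} These lie in $U\cap\widetilde G$, so they are covered.

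\emph{Light edges.} Their total weight is at most
\[
\theta\sum_{e\in M^*}\|d_{j(e)}\|_e^2\le2\theta\bigl(\|d_1\|^2+\Delta^2\bigr).
\]
By Lemmas~\ref{lem:basic} and~\ref{lem:agree}, this has expectation at most $6\theta\mu$.

\emph{The remaining edges.} Let $M_0$ be the set of edges of $M^*$ that are neither light nor marked. An edge $e=uv\in M_0$ has $\pi_e<1$. So P2 applies to all of its blocks, and $\ip{a_b}{d_{j(e)}}\ge\ell_b$ for each $b\in\cB(e)$.

Call a block \emph{free} if its support is disjoint from $K$. At most $\bar y_u/\ell_b+1$ blocks of $e$ meet $K$ on the line of $u$, and likewise for $v$. The total length $f_e$ of the free blocks of $e$ therefore satisfies
\begin{equation}\label{eq:free}
w_e\le\bar y_u+\bar y_v+f_e+2w_e/q .
\end{equation}
Let $S_e$ be the union of the supports of these free blocks. Then $|S_e|=2f_e$, and
\[
f_e\le\ip{d_{j(e)}}{\one_{S_e}}\le\ip{d_1}{\one_{S_e}}+\|d_{j(e)}-d_1\|_e\sqrt{2f_e}.
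\]
The sets $S_e$ are disjoint from each other and from $K$. Put $f=\sum_{e\in M_0}f_e$. Summing over $M_0$ and applying Cauchy--Schwarz gives $f\le(\xi+\Delta)\sqrt{2f}$, so $f\le2(\xi+\Delta)^2$. Since $\xi^2\le2\mu$, Lemmas~\ref{lem:agree} and~\ref{lem:outside} yield
\[
\E f\le\tfrac12\E|K|+8\sqrt\delta\,\mu+4\sqrt{2\mu}\cdot6\sqrt{\delta\mu}+72\delta\mu\le\tfrac12\E|K|+54\sqrt\delta\,\mu .
\]

We now add up the three parts. Since $M^*$ is a matching, each $\bar y_u$ is used at most once. By \eqref{eq:free} and \eqref{eq:K},
\[
\mu\le\E|K|+\E f+\Bigl(\frac2q+6\theta\Bigr)\mu\le\frac32\,\E\mu_w(U)+\Bigl(54\sqrt\delta+\frac2q+9\theta\Bigr)\mu=\frac32\,\E\mu_w(U)+\epsilon\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coreset}]
Every machine sends at most $2T=O(n/\epsilon^{3.5})$ edges, and runs in polynomial time by Lemma~\ref{lem:basic}. Condition on the partition. By Lemma~\ref{lem:size} and the Chernoff bound, a given machine selects more than $2T$ edges with probability at most $e^{-T/3}\le18/T^2\le18\delta^2/n^2$. At most $n^2$ machines receive an edge. So the coordinator receives all of $U$, except with probability $18\delta^2\le\epsilon/3$. By Lemma~\ref{lem:ratio}, the expected weight of its matching is at least $\frac23(1-\epsilon)\mu-\frac\epsilon3\mu=(\frac23-\epsilon)\mu$.
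\end{proof}

\section{Optimality of $2/3$ in the Simultaneous Robust Model}\label{sec:lower}

We derive Theorems~\ref{thm:lower} and~\ref{thm:few} from the following proposition, which turns any RS graph with large matchings into a lower bound.

\begin{proposition}\label{prop:lower}
Let $\epsilon\in(0,\frac13)$ and $\eta=1/\lceil4/\epsilon^2\rceil$. There is a constant $c=c(\epsilon)\ge2$ with the following property. Suppose that an $(N,r,t)$-RS graph exists with $(\frac12-\eta)N\le r\le N/2$, and that
\[
k\ge c\log N,\qquad n\ge c\,Nk\log n,\qquad s\le tn/c .
\]
Then for every $k$-machine protocol with $s$-bit messages, there is a bipartite $n$-vertex graph $G$ on which the output $M$ satisfies $\Pr[\,|M\cap G|\ge(\frac23+\epsilon)\mu(G)\,]\le\epsilon$.
\end{proposition}

Section~\ref{sec:hard} defines a distribution over graphs, and Section~\ref{sec:structure} shows that beating $2/3$ requires many of its \emph{hidden} edges. Section~\ref{sec:info} shows that the coordinator finds few of them.

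\subsection{The Hard Distribution}\label{sec:hard}
The outer edges are masked using the next lemma, which is proved in Appendix~\ref{app:mask}.

\begin{lemma}\label{lem:mask}
Let $A\ge2$ and $L\ge1$ be integers. There are random variables $D_0,D_1$ with values in $\{0,1,\dots,AL^2\}$ such that:
\begin{enumerate}
\item $\Pr[D_0=0]\ge1-7/A$ and $\Pr[D_1=1]\ge1-7/A$;
\item $d_{\mathrm{TV}}\bigl(\Bin(D_0,1/k),\Bin(D_1,1/k)\bigr)\le2^{-L}$ for every $k\ge11AL$.
\end{enumerate}
\end{lemma}

\begin{defn}[Parameters]
Let $L_0$ be a sufficiently large integer depending only on $\eta$. Set
\[
\Lambda=\frac2\eta,\qquad A=\frac{14\Lambda}\eta,\qquad L=L_0+2\lceil\log(Nk)\rceil,\qquad g=2^{\Lambda/\eta}L,\qquad B=kg .
\]
Let $n_0=2(1+\Lambda)NB$, $h=\lfloor n/n_0\rfloor$ and $n'=hNB$.
\end{defn}

Since $Nk\le2^{L/2}$ and $L\log(2^{\Lambda/\eta}L)\,2^{-L/2}\to0$ as $L\to\infty$, we can choose $L_0$ so that
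\begin{equation}\label{eq:kappa}
\kappa:=2\Lambda NB\cdot2^{-L}\log g\le\frac{\eta^2}{12\Lambda}.
\end{equation}
Now take $c$ large. As $N\ge2$, the assumption $k\ge c\log N$ gives $k\ge11AL$. In particular, $k\ge\Lambda$ and $B\ge AL^2$. The assumption on $n$ gives $L\le(L_0+4)\log n$ and $n\ge n_0$. Hence $n'\ge n/(4(1+\Lambda))$, and the assumption on $s$ gives
\begin{equation}\label{eq:s}
\frac st\le\frac{\eta^2}{12\Lambda}\,n'.
\end{equation}

Let $\Gamma$ be the RS graph, with sides $P,Q$ and induced matchings $M_1,\dots,M_t$. The graph $G$ consists of $h$ independent vertex-disjoint \emph{gadgets} on $n_0$ vertices each, together with isolated vertices. A gadget is drawn as follows.

\begin{description}
\item[Vertices] Each vertex $a$ of $\Gamma$ becomes a \emph{cluster} $C_a$ of $B$ vertices and a \emph{pool} $O_a$ of $\Lambda B$ further vertices. Every cluster is divided into $k$ \emph{groups} of size $g$.

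\item[Inner edges] For each edge $aa'$ of $\Gamma$ with $a\in P$, and each $u\in C_a$, the pair $\sigma=(u,a')$ is a \emph{slot}. A slot is a \emph{hub} with probability $\eta$, and is \emph{regular} otherwise. It has $k$ \emph{positions}, one for each group of $C_{a'}$. All positions of a hub are \emph{present}. Each position of a regular slot is present with probability $\Lambda/k$. Every position $p$ has a \emph{label} $X_p$, which is a uniformly random vertex of its group. If $p$ is present, we add the edge between $u$ and $X_p$.

\item[Outer edges] Choose $i^*\in[t]$ uniformly. The clusters and pools of the vertices of $M_{i^*}$ are \emph{special}, and so are the slots of its edges. Each vertex of a pool $O_a$ draws a degree, distributed as $D_0$ if $O_a$ is special and as $D_1$ otherwise. It is joined to a uniformly random subset of $C_a$ of that size.
\end{description}
Apart from the dependencies just stated, all choices are independent. In particular, the inner edges do not depend on $i^*$. The graph is simple and bipartite, with the clusters of $P$ and the pools of $Q$ on one side.

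\begin{defn}
A position is \emph{hidden} if it is present and its slot is both special and regular. We also call its edge hidden.
\end{defn}

\subsection{Matchings in the Hard Distribution}\label{sec:structure}

\begin{lemma}\label{lem:opt}
There is a random variable $Z\ge0$ with $\E Z\le2\eta n'$ such that $\mu(G)\ge\frac32n'-Z$.
\end{lemma}
\begin{proof}
Match each vertex of a non-special cluster to a pool neighbor of degree one, if it has such a neighbor. Since $\Pr[D_1=1]\ge1/2$, a given vertex stays unmatched with probability at most
\[
\Bigl(1-\frac1{2B}\Bigr)^{\Lambda B}\le e^{-\Lambda/2}\le\eta .
\]

For each edge $aa'\in M_{i^*}$ with $a\in P$, match the vertices of $C_a$ greedily into $C_{a'}$, one at a time. Suppose that $m$ vertices of $C_{a'}$ are still free. Each position of the next slot is present with probability at least $\Lambda/k$, so the next vertex has no free neighbor with probability at most $e^{-\Lambda m/B}$. For the $i$th vertex, $m\ge B-i+1$. The expected number of unmatched vertices in $C_a$ is thus at most $\sum_{m\ge1}e^{-\Lambda m/B}\le B/\Lambda\le\eta B$.

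In total we try to match $(2N-r)Bh$ vertices, and this number lies between $\frac32n'$ and $2n'$. Let $Z$ be the number of failures.
\end{proof}

\begin{lemma}\label{lem:alg}
There is a random variable $Z'\ge0$ with $\E Z'\le\eta n'$ such that every matching of $G$ has at most $(1+2\eta)n'+Z'$ edges that are not hidden.
\end{lemma}
\begin{proof}
At most $2(N-r)Bh\le(1+2\eta)n'$ edges of the matching touch a non-special cluster. Any other edge is an outer edge of a special pool, or an inner edge between two special clusters. In the second case it belongs to a special slot, because $M_{i^*}$ is induced. If it is not hidden, then this slot is a hub.

Let $Z'$ be the number of non-isolated vertices in special pools plus the number of special hubs. Each of these accounts for at most one edge of the matching. Moreover,
\[
\E Z'\le2rh\cdot\Lambda B\cdot\frac7A+\eta rBh\le\eta n'.\qedhere
\]
\end{proof}

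\subsection{The Coordinator Finds Few Hidden Edges}\label{sec:info}
Fix the random bits of the protocol. The remaining randomness is that of $G$ and of its partition. We generate the partition by giving each outer edge and each present position an independent, uniformly random owner in $[k]$.

Let $\cW$ consist of all random choices \emph{except the labels}. The labels are independent of each other and of $\cW$. Let $\cP_j$ be the set of present positions owned by machine $j$, and let $\cW_j$ consist of $\cP_j$ and the outer edges of machine $j$. The message $\Pi_j$ is a function of $\cW_j$ and the labels $(X_p)_{p\in\cP_j}$.

Fix an ordering of the positions. For a given value of $\cW_j$ and for $p\in\cP_j$, define
\[
\iota_p=I\bigl(X_p\,;\,\Pi_j\bigm|(X_{p'})_{p'\in\cP_j,\,p'<p}\bigr),
\]
where only the labels are random. Thus $\iota_p$ is a function of $\cW_j$. By the chain rule,
\begin{equation}\label{eq:iota}
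\sum_{p\in\cP_j}\iota_p\le s,\qquad\text{and}\qquad0\le\iota_p\le\log g .
\end{equation}

\begin{claim}\label{clm:fano}
For every value of $\cW$ and every present position $p$, the conditional probability that $M$ contains the edge of $p$ is at most $\iota_p+\eta/\Lambda$.
\end{claim}
\begin{proof}
Fix $\cW$, and let $j$ be the owner of $p$. The other messages are functions of labels outside $\cP_j$, so they are jointly independent of $(X_p,\Pi_j)$. Since $X_p$ is also independent of the earlier labels,
\[
I(X_p;\Pi_1,\dots,\Pi_k)=I(X_p;\Pi_j)\le\iota_p .
\]
Let $(u,a')$ be the slot of $p$. The partner of $u$ in $M$, if it exists, is a guess for $X_p$ that depends only on the messages. Apply Theorem~\ref{thm:fano}, and use $\log g\ge\Lambda/\eta\ge1$.
\end{proof}

The next two claims say that a machine knows neither which of its slots are regular nor which are special.

\begin{claim}\label{clm:hub}
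For every value of $\cP_j$ and every $p\in\cP_j$, the conditional probability that the slot of $p$ is regular is at most $3\Lambda/(\eta k)$.
\end{claim}
\begin{proof}
Different slots are independent, so only the part of $\cP_j$ inside this slot matters. Let it consist of $m\ge1$ positions. For a hub, this particular set has probability $k^{-m}(1-1/k)^{k-m}\ge k^{-m}/3$. For a regular slot, it has probability at most $(\Lambda/k^2)^m$. The likelihood ratio is at most $3(\Lambda/k)^m\le3\Lambda/k$, and a slot is a hub with probability $\eta$. The claim follows from Bayes' rule.
\end{proof}

\begin{claim}\label{clm:index}
Fix a machine $j$ and a gadget $\alpha$. Let $\rho_{\alpha,i}$ be the probability that $i^*=i$ in this gadget, given the outer edges of machine $j$. Then
\[
\E\sum_{i=1}^t\Bigl|\rho_{\alpha,i}-\frac1t\Bigr|\le4\Lambda NB\cdot2^{-L}.
\]
\end{claim}
\begin{proof}
Gadgets are independent, so we only need to consider the outer edges of machine $j$ inside $\alpha$. Let $\nu_i$ be their distribution given $i^*=i$. Under $\nu_i$, the pool vertices have independent neighborhoods. Each neighborhood is a uniformly random subset of the corresponding cluster, of size $\Bin(D_0,1/k)$ or $\Bin(D_1,1/k)$. There are $2\Lambda NB$ pool vertices, so Lemma~\ref{lem:mask} gives $d_{\mathrm{TV}}(\nu_i,\nu_{i'})\le2\Lambda NB\cdot2^{-L}$ for all $i,i'$.

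Let $\bar\nu$ be the average of the $\nu_i$. By Bayes' rule, the expectation in the claim equals $\frac1t\sum_i2\,d_{\mathrm{TV}}(\nu_i,\bar\nu)$. The bound follows by convexity.
\end{proof}

\begin{lemma}\label{lem:hidden}
The number $Y$ of hidden edges in $M$ satisfies $\E Y\le\eta n'$.
\end{lemma}
\begin{proof}
The set of hidden positions is determined by $\cW$, and its expected size is at most $\Lambda rBh\le\Lambda n'/2$. By Claim~\ref{clm:fano}, and since $\iota_p$ is a function of $\cW_j$ for $p\in\cP_j$,
\begin{equation}\label{eq:Y}
\E Y\le\frac{\eta n'}2+\sum_{j=1}^k\E\sum_{p\in\cP_j}\iota_p\cdot\Pr[p\text{ is hidden}\mid\cW_j].
\end{equation}

Fix $j$. Let $\cP_{j,\alpha,i}$ be the set of positions of $\cP_j$ that lie in gadget $\alpha$, in slots of $M_i$. The special indices and the outer edges with their owners are jointly independent of the slot types and $\cP_j$. So for $p\in\cP_{j,\alpha,i}$, Claim~\ref{clm:hub} gives
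\[
\Pr[p\text{ is hidden}\mid\cW_j]\le\frac{3\Lambda}{\eta k}\,\rho_{\alpha,i}.
\]
By \eqref{eq:iota},
\[
\sum_{\alpha,i}\ \sum_{p\in\cP_{j,\alpha,i}}\iota_p\,\rho_{\alpha,i}\le\frac st+\log g\cdot\sum_{\alpha,i}|\cP_{j,\alpha,i}|\cdot\Bigl|\rho_{\alpha,i}-\frac1t\Bigr|.
\]
The two factors in the last sum are independent. The matching $M_i$ has $rB$ slots in a gadget, and each slot contributes at most one position to $\cP_j$ in expectation. Hence $\E|\cP_{j,\alpha,i}|\le NB/2$. By Claim~\ref{clm:index}, the right-hand side has expectation at most
\[
\frac st+\log g\cdot h\cdot\frac{NB}2\cdot4\Lambda NB\cdot2^{-L}=\frac st+\kappa n'\le\frac{\eta^2}{6\Lambda}\,n',
\]
where we used \eqref{eq:kappa} and \eqref{eq:s}. Substituting into \eqref{eq:Y} gives
\[
\E Y\le\frac{\eta n'}2+k\cdot\frac{3\Lambda}{\eta k}\cdot\frac{\eta^2n'}{6\Lambda}=\eta n'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
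Suppose that $|M\cap G|\ge(\frac23+\epsilon)\mu(G)$. Since $\frac23+\epsilon\le1$, Lemmas~\ref{lem:opt} and~\ref{lem:alg} give
\[
(1+2\eta)n'+Z'+Y\ge\Bigl(1+\frac{3\epsilon}2\Bigr)n'-Z .
\]
As $\eta\le\epsilon/4$, this forces $Z+Z'+Y\ge\epsilon n'$. Together with Lemma~\ref{lem:hidden}, the same two lemmas give $\E[Z+Z'+Y]\le4\eta n'$. By Markov's inequality, the event has probability at most $4\eta/\epsilon\le\epsilon$.

This holds for every setting of the random bits of the protocol. By averaging, some graph $G$ in the support of the distribution has success probability at most $\epsilon$ over the partition and the random bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $N=\lfloor n^{\min\{\gamma/2,\,1/c\}}\rfloor$. Then $c\log N\le\log n\le k$, and $cNk\log n\le n$ for large $n$. Theorem~\ref{thm:rs} gives a suitable RS graph with $t=n^{\Omega(1/\log\log n)}$. By Proposition~\ref{prop:lower}, $s>tn/c=n^{1+\Omega(1/\log\log n)}$.
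\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Take $N=\lfloor2^{k/c}\rfloor$, so that $c\log N\le k$. Since $k\le\log n$ and $c\ge2$, we have $N\le\sqrt n$. As $n\ge2^k$ is large, it follows that $cNk\log n\le n$. Theorem~\ref{thm:rs} gives $t=2^{\Omega(k/\log k)}$, and Proposition~\ref{prop:lower} gives $s>tn/c=n\cdot2^{\Omega(k/\log k)}$.
\end{proof}

\appendix
\section{Omitted Proof from Section~\ref{sec:lower}}
\subsection{Proof of Lemma~\ref{lem:mask}}\label{app:mask}

The construction is the dual polynomial for the OR function of \v{S}palek \cite{Spa08}, with the points spread out as in Bun and Thaler \cite{BT13}. We give the full calculation.

\begin{proof}[Proof of Lemma~\ref{lem:mask}]
Let $S=\{0,1\}\cup\{Aj^2:1\le j\le L\}$, a set of $L+2$ points. For $z\in S$, define
\[
\nu(z)=\prod_{z'\in S\setminus\{z\}}\frac1{z-z'}.
\]
For a polynomial $p$, the sum $\sum_z\nu(z)p(z)$ is the coefficient of degree $L+1$ in the Lagrange interpolant of $p$ on $S$. It therefore vanishes if $\deg p\le L$. In particular, the positive and negative parts of $\nu$ have the same total mass, which we call $m$.

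The signs of $\nu$ alternate along $S$, so $\nu(0)$ and $\nu(1)$ have opposite signs. For $i\in\{0,1\}$, let $D_i$ take the value $z$ with probability $|\nu(z)|/m$, where $z$ ranges over the points at which $\nu$ has the sign of $\nu(i)$. Then $\E p(D_0)=\E p(D_1)$ whenever $\deg p\le L$.

\emph{Property 1.} We have $|\nu(0)|^{-1}=A^L(L!)^2$. Also,
\[
\prod_{i\in[L]\setminus\{j\}}|j^2-i^2|=\frac{(L-j)!\,(L+j)!}{2j^2},\qquad\text{so}\qquad|\nu(Aj^2)|^{-1}=\frac{A^L(Aj^2-1)(L-j)!\,(L+j)!}2 .
\]
Since $(L!)^2\le(L-j)!\,(L+j)!$ and $m\ge|\nu(0)|$,
\[
\frac1m\sum_{j=1}^L|\nu(Aj^2)|\le\sum_{j\ge1}\frac2{Aj^2-1}\le\frac4A\cdot\frac{\pi^2}6\le\frac7A .
\]
Every value of $D_0$ other than $0$, and every value of $D_1$ other than $1$, has the form $Aj^2$. This proves the first property.

\emph{Property 2.} The probability generating function of $\Bin(D_i,1/k)$ is
\[
\E\Bigl(1+\frac{\zeta-1}k\Bigr)^{D_i}=\sum_{j\ge0}\E\binom{D_i}j\,\frac{(\zeta-1)^j}{k^j}.
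\]
The terms with $j\le L$ are the same for $i=0$ and $i=1$. For $j>L$, both binomial moments lie between $0$ and $(eAL^2/j)^j\le(eAL)^j$. The coefficients of $(\zeta-1)^j$ have absolute values summing to $2^j$. So for $k\ge11AL\ge4eAL$, the $\ell_1$ distance between the two distributions is at most
\[
\sum_{j>L}\Bigl(\frac{2eAL}k\Bigr)^j\le\sum_{j>L}2^{-j}=2^{-L}.\qedhere
\]
\end{proof}

\end{document}
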